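\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cS{\mathcal{S}}
\def\cE{\mathcal{E}}
\def\cA{\mathcal{A}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\CUT}{CUT}
\DeclareMathOperator{\BQP}{BQP}
\DeclareMathOperator{\MP}{MP}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\title{Counting Facets of Cut and Boolean Quadric Polytopes:\\ Nested Tight Sets, Sharp Growth Rate and Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle\allowdisplaybreaks

\begin{abstract}
Many classes of facets of the cut polytope are known, but it has remained open whether the total number of its facets is exponential or super-exponential in the dimension. We show that the cut polytope of the complete graph on $n$ nodes has $n^{(3/4+o(1))n^2}$ facets. In terms of the dimension $d$, this number is $d^{(3/4+o(1))d}$. The same formula in $d$ holds for the boolean quadric polytope, and for the number of tight two-party Bell inequalities with two outcomes and equally many settings for both parties. For the lower bound, we split a multilinear set into fibers on which the tight points form nested families, and we choose these families independently. We then lift the resulting inequalities to facets with $o(n)$ additional variables. Finally, we deduce super-exponential bounds for cardinality constrained boolean quadric polytopes and for the linear ordering polytope.
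\end{abstract}

\section{Introduction}

This paper concerns the number of facets of the polytopes
\begin{align*}
\CUT(G)&=\conv\Big\{\big(|x_i-x_j|\big)_{ij\in E}:x\in\{0,1\}^V\Big\},\\
\BQP(G)&=\conv\Big\{\big(x,(x_ix_j)_{ij\in E}\big):x\in\{0,1\}^V\Big\},
\end{align*}
where $G=(V,E)$ is a graph. They are called the {\em cut polytope} \cite{BM} and the {\em boolean quadric polytope} \cite{Padberg} of $G$, and they have dimensions $|E|$ and $|V|+|E|$. We write $f(P)$ for the number of facets of a polytope $P$ and take logarithms to base 2. We prove that
\begin{equation}\label{eq:intro}
\tfrac34n^2\log n-O(n^2\log\log n)~\le~\log f(\CUT(K_n))~\le~\tfrac34n^2\log n+O(n^2),
\end{equation}
and we obtain equally precise estimates for $\BQP(K_n)$, $\CUT(K_{n,n})$ and $\BQP(K_{n,n})$.

The maximum cut problem and binary quadratic optimization are linear optimization problems over these polytopes. The two families are closely related: $\BQP(G)$ is linearly isomorphic to the cut polytope of the graph obtained from $G$ by adding a node adjacent to all others \cite{DeSimone}. In physics, the facets of $\BQP(K_{n,n})$ are the tight Bell inequalities for two parties with $n$ two-outcome settings each, and the facets of $\CUT(K_{n,n})$ are the tight correlation inequalities \cite{AIIS,Pitowsky}.

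A large number of facet classes have been found, see the book of Deza and Laurent \cite{DL}. Complete lists exist only for small graphs. For $n=5,6,7,8$, the polytope $\CUT(K_n)$ has $56$, $368$, $116764$ and $217093472$ facets \cite{DD,DL}. These numbers make cut polytopes natural candidates for super-exponential growth in the dimension; see Ziegler \cite{Ziegler} for background. Werner and Wolf \cite[Section 8.2]{WW} discuss the corresponding counting problem for Bell inequalities. We know of no earlier lower bound that is super-exponential in the dimension for any of the four polytopes above.

More is known when the vertex set can be chosen freely. Fleiner, Kaibel and Rote \cite{FKR} showed that a 0/1 polytope of large dimension $d$ has at most $30(d-2)!$ facets. B\'ar\'any and P\'or \cite{BP} obtained $d^{(1/4-o(1))d}$ facets with a random construction, and the constant $1/4$ was raised to $1/2$ by Gatzouras, Giannopoulos and Markoulakis \cite{GGM}, see also \cite{Friedland}. Recently, Castillo and Ferroni \cite{CF} constructed 0/1 polytopes with at least $(d-\lceil2\log d\rceil-1)!$ facets. They lift the layers of a cube to heights $k(k+1)/2$ and add points that fix the coefficients of a few auxiliary coordinates. We use the same heights, and our lifting step has a similar purpose. However, these results give no lower bound for a prescribed polytope, and \eqref{eq:intro} shows that cut polytopes have a different exponent.

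Our starting point is the method that Chen, Dash and G\"unl\"uk \cite[Section 2]{CDG} developed for multilinear sets with cardinality constraints. They split the set into fibers over the vertices of a simplex. On each fiber, a linear function is optimized greedily, so an optimal point depends only on the pattern of signs and order of the coefficients. Asking for tightness on every fiber then gives a nonsingular linear system, which persists under perturbations that preserve the pattern. In their setting all fibers share one coefficient vector, and the method shows that facets have a very restricted form. We apply it to sets in which each fiber has its own coefficient vector. The patterns can then be chosen independently, and their numbers multiply.

Section 2 collects basic facts on multilinear polytopes and proves the upper bound. In Section 3, we build a polyhedron of valid inequalities with many vertices. In Section 4, we convert these vertices into facets and prove the main result. Section 5 gives consequences for other polytopes.

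\section{Preliminaries}

We write $[k]=\{1,\ldots,k\}$, and we use $e_i$ for a unit vector and $|y|$ for the number of ones in a binary vector $y$.

\subsection{Faces of multilinear polytopes}

Let $J$ be a finite set. For $z\in\{0,1\}^J$ and $S\subseteq J$, let $z^S=\prod_{j\in S}z_j$. The {\em multilinear polytope} of a family $\cS$ of nonempty subsets of $J$ is
\[\MP(\cS)=\conv\big\{(z^S)_{S\in\cS}:z\in\{0,1\}^J\big\}.\]
Affine functions on $\MP(\cS)$ correspond to linear combinations of $1$ and the monomials $z^S$, $S\in\cS$. We call these {\em $\cS$-polynomials}. We use the following standard facts.
\begin{enumerate}[~~F1.]\setlength{\itemsep}{0pt}
\item If $P'$ is a nonempty face of a polytope $P$, then $f(P)\ge f(P')$. Indeed, each facet of $P'$ is the intersection of $P'$ with a facet of $P$.
\item Let $\Omega\subseteq\{0,1\}^J$ be the set of points that give the vertices of a face $P'$ of $\MP(\cS)$. Let $F$ be an $\cS$-polynomial that is nonnegative and not identically zero on $\Omega$. Suppose that every $\cS$-polynomial vanishing at the zeros of $F$ in $\Omega$ agrees on $\Omega$ with a multiple of $F$. Then $F\ge0$ defines a facet of $P'$.
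\item Call $W\subseteq\{0,1\}^J$ {\em down-closed} if $z\in W$ and $z'\le z$ imply $z'\in W$ for binary $z'$. If a multilinear polynomial vanishes on a down-closed set $W$, then its coefficient of $z^S$ is zero whenever the incidence vector of $S$ is in $W$. This follows by induction on $|S|$.
\end{enumerate}

We also need one family of facets of the boolean quadric polytope. These are inequalities of Boros and Hammer \cite{BH}, that is, hypermetric inequalities up to switching \cite{DL}. For an integer $m\ge0$, let $\lambda\in\Z^{13(m+1)}$ have 13 entries equal to $2^i$ for each $i=0,\ldots,m$, with $\lambda_1=\lambda_2=1$.

\begin{lem}\label{lem:hyper}
Let $t$ be an integer with $2\cdot2^m\le t\le7\cdot2^m$. Let $F(\sigma)$ be a multilinear polynomial of degree at most two that vanishes at all binary $\sigma$ with $\lambda^T\sigma\in\{t,t+1\}$, and let $2\gamma$ be its coefficient of $\sigma_1\sigma_2$. Then $F(\sigma)=\gamma(\lambda^T\sigma-t)(\lambda^T\sigma-t-1)$ for all binary $\sigma$.
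\end{lem}

The proof eliminates the variables in order of increasing weight. It is given in the Appendix.

\subsection{An upper bound}

The next lemma combines a count of lattice points with Maurey's sampling argument \cite{Pisier}.

\begin{lem}\label{lem:upper}
Let $1\le n\le d$ and let $X\subseteq\{0,1\}^d$ have at most $2^n$ points. Then $\conv(X)$ has at most $(17\sqrt{nd})^d$ nonempty proper faces.
\end{lem}
\begin{proof}
Let $P=\conv(X)$. For each nonempty proper face, choose $d$ of its vertices, with repetitions allowed, that affinely span it. Their average is in the relative interior of the face. Distinct faces therefore give distinct sums, and it is enough to bound $|dP\cap\Z^d|$.

Let $k=\lceil d/n\rceil$. Any $x\in P$ is the mean of a distribution on $X$, in which each coordinate has variance at most $1/4$. The average of $k$ independent samples has expected squared distance at most $d/(4k)\le n/4$ from $x$. There are at most $2^{nk}\le4^d$ possible averages, so $dP$ is covered by $4^d$ balls of radius $d\sqrt n/2$.

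The unit cubes centered at the integer points of one such ball lie in a ball of radius $d\sqrt n/2+\sqrt d/2\le d\sqrt n$. The latter has volume at most $(2\pi\mathrm e/d)^{d/2}(d\sqrt n)^d$. As $4\sqrt{2\pi\mathrm e}<17$, the bound follows.
\end{proof}

\section{Valid inequalities with nested tight sets}\label{sec:vertices}

We first consider an easier problem, in which part of the inequality is a fixed function that need not be a polynomial of low degree.

\begin{defn}
Let $\cE$ be a family of nonempty subsets of $J$. For $q\in\R^{\cE\cup\{\emptyset\}}$, let $q(z)=q_\emptyset+\sum_{S\in\cE}q_Sz^S$. Given $Z\subseteq\{0,1\}^J$ and a {\em height function} $h:Z\to\R$, define
\[P_\cE(Z,h)=\big\{q\in\R^{\cE\cup\{\emptyset\}}:h(z)+q(z)\ge0\text{ for all }z\in Z\big\}.\]
\end{defn}

Our aim is to make this polyhedron have many vertices. The following example shows the basic mechanism.

\begin{example}\label{ex:basic}
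Let $a\in\{e_1,\ldots,e_p\}$ and $y\in\{0,1\}^b$, and let $\pi^1,\ldots,\pi^p$ be permutations of $(1,\ldots,b)$. Then
\[\sum_{r=1}^p\sum_{j=1}^b\pi^r_j\,a_ry_j~\ge~\frac{|y|(|y|+1)}2.\]
On the fiber $a=e_r$, equality holds exactly for the incidence vectors of the nested sets $\{j:\pi^r_j\le k\}$. These points determine the coefficients $\pi^r$. We obtain $(b!)^p$ inequalities, or about $b$ choices per coefficient.
\end{example}

To match Lemma \ref{lem:upper} we need about $b^{3/2}$ choices per coefficient. The extra factor will come from perturbations of the coefficients that preserve their order.

\subsection{A pair of nested families}

Let $b\ge4$ and $2\le T\le b/2$ be integers. Let $\Theta_T$ be the set of tuples $\theta=(\tau,\tau',y,y')$, where $\tau,\tau'\in[T]$ are coprime and $y,y'\in\{0,1\}^b$ satisfy $|y|=|y'|\ge1$. Writing $k=|y|$, define
\begin{equation}\label{eq:eta}
\eta(\theta)=\frac{\tau^2}{\tau'}-b^5(\tau+\tau')\frac{k(k+1)}2.
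\end{equation}
We call the numbers $\tau/\tau'$ with $\tau,\tau'\in[T]$ {\em ratios}. Distinct ratios differ by at least $T^{-2}$.

\begin{defn}
A {\em pattern} for $\Theta_T$ consists of two permutations $\pi,\pi'$ of $(1,\ldots,b)$ and, for each $k\in[b]$, two consecutive ratios $\rho_k<\rho_k^+$. Let $y^k$ and $y'^k$ be the incidence vectors of $\{j:\pi_j\le k\}$ and $\{j:\pi'_j\le k\}$. The pattern {\em selects} the $2b$ tuples $(\tau,\tau',y^k,y'^k)\in\Theta_T$ with $k\in[b]$ and $\tau/\tau'\in\{\rho_k,\rho_k^+\}$.
\end{defn}

Distinct patterns select distinct sets of tuples. The reciprocal squares of the primes sum to less than $1/2$, so there are at least $T^2/2$ ratios. Hence there are at least $T^2/2-1\ge T^2/4$ consecutive pairs. As $b!\ge(b/4)^b$, the number of patterns is at least
\begin{equation}\label{eq:patterns}
(b!)^2(T^2/4)^b~\ge~(bT/8)^{2b}.
\end{equation}

\begin{lem}\label{lem:pair}
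Let $\eta':\Theta_T\to\R$ satisfy $|\eta'-\eta|\le b^{-7}$, and fix a pattern. There is a unique $(w,w')\in\R^b\times\R^b$ for which
\begin{equation}\label{eq:slack}
\eta'(\theta)+\tau w^Ty+\tau'w'^Ty'
\end{equation}
is zero at all selected tuples. For this $(w,w')$, expression \eqref{eq:slack} is positive at all other tuples, and $\|w\|_\infty,\|w'\|_\infty\le b^7$.
\end{lem}
\begin{proof}
Let $\epsilon=\eta'-\eta$, and write $w=b^5\pi+\xi$ and $w'=b^5\pi'+\xi'$. With $k=|y|$, expression \eqref{eq:slack} equals
\begin{equation}\label{eq:slack2}
b^5\tau\Big(\pi^Ty-\tfrac{k(k+1)}2\Big)+b^5\tau'\Big(\pi'^Ty'-\tfrac{k(k+1)}2\Big)+\frac{\tau^2}{\tau'}+\tau\xi^Ty+\tau'\xi'^Ty'+\epsilon(\theta).
\end{equation}
The two terms in parentheses are nonnegative integers, and both are zero exactly when $(y,y')=(y^k,y'^k)$. Each of the two nested families is a basis of $\R^b$. We can therefore use $t_k=\xi^Ty^k$ and $t'_k=\xi'^Ty'^k$, $k\in[b]$, as coordinates for $(w,w')$. We distinguish two kinds of tuples.

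\medskip\noindent{\bf Case 1:} $(y,y')=(y^k,y'^k)$. With $\rho=\tau/\tau'$, expression \eqref{eq:slack2} becomes
\begin{equation}\label{eq:slack3}
\tau'\big(\rho^2+t_k\rho+t'_k+\epsilon(\theta)/\tau'\big).
\end{equation}
Let $\psi_k$ be the affine function of $\rho$ that agrees with $\epsilon(\theta)/\tau'$ at $\rho_k$ and $\rho_k^+$. Then \eqref{eq:slack3} vanishes at these two ratios if and only if
\begin{equation}\label{eq:interp}
\rho^2+t_k\rho+t'_k=(\rho-\rho_k)(\rho-\rho_k^+)-\psi_k(\rho)
\end{equation}
as polynomials in $\rho$. This determines $t_k$ and $t'_k$, and proves existence and uniqueness.

The slope of $\psi_k$ is at most $2b^{-7}T^2$ in absolute value, so $|\psi_k|\le3b^{-7}T^3$ on $[0,T]$. Any other ratio $\rho$ lies outside $[\rho_k,\rho_k^+]$ and satisfies $(\rho-\rho_k)(\rho-\rho_k^+)\ge T^{-4}$. At such a ratio, \eqref{eq:slack3} is at least $\tau'(T^{-4}-4b^{-7}T^3)$, which is positive because $T\le b/2$.

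Equation \eqref{eq:interp} also gives $|t_k|\le2T+1$ and $|t'_k|\le T^2+1$, and both bounds are at most $b^2/2$. The entries of $\xi$ are the differences $t_k-t_{k-1}$, where $t_0=0$, and similarly for $\xi'$. Therefore $\|\xi\|_\infty,\|\xi'\|_\infty\le b^2$ and $\|w\|_\infty,\|w'\|_\infty\le b^6+b^2\le b^7$.

\medskip\noindent{\bf Case 2:} $(y,y')\ne(y^k,y'^k)$. Here \eqref{eq:slack2} is at least $b^5-(\tau+\tau')b^3-1\ge b^5-b^4-1>0$.
\end{proof}

\subsection{Construction of the points and heights}\label{sec:construction}

The vectors $(\tau y,\tau'y')$ in Lemma \ref{lem:pair} are not binary. We produce the multipliers $\tau$ and $\tau'$ as Fourier coefficients of binary vectors. This device comes from the coin-weighing constructions of Lindstr\"om \cite{Lindstrom} and Cantor and Mills \cite{CM}; see Bshouty \cite{Bshouty} for its Fourier form.

Let $\mu\ge2$ and $b=2^\mu$, and index the coordinates of $\R^b$ by $v\in\{0,1\}^\mu$. The vectors $\chi_I$, $I\subseteq[\mu]$, with entries $(-1)^{\sum_{i\in I}v_i}$ form an orthogonal basis. Every $c\in\{0,1\}^b$ can be written as $c=\sum_I\hat c(I)\chi_I$, where $\hat c(I)=c^T\chi_I/b\in[-1,1]$.

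Let $T_I=\max\{1,2^{|I|-1}\}$ be the number of strings in $\{0,1\}^I$ with an even number of ones. For $\tau\in[T_I]$, define $\varphi_{I,\tau}\in\{0,1\}^b$ as follows. Its entry at $v$ is 1 if and only if the restriction of $v$ to $I$ is among the lexicographically first $\tau$ of these strings. This entry depends only on the restriction, and $\chi_I$ equals 1 on the support of $\varphi_{I,\tau}$. Consequently,
\begin{equation}\label{eq:triangular}
\hat\varphi_{I,\tau}(I)=\tau2^{-|I|},\qquad\hat\varphi_{I,\tau}(I')=0~\text{ for }I'\not\subseteq I.
\end{equation}

Next let $\kappa\ge2$ and $p\ge1$ be integers, and let $C=2^\kappa$. We call the elements of $\{0,1\}^\kappa$ {\em classes}. Consider two classes at Hamming distance $D\ge2$, and let $i$ be the first coordinate in which they differ. We write the pair as $(\alpha,\beta)$, where $\alpha_i=0$ and $\beta_i=1$. Its {\em partner} is
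\[(\alpha',\beta')=(\beta+e_i,~\alpha+e_i)\pmod2.\]
The partner has the same $D$ and $i$, and its own partner is $(\alpha,\beta)$. The four classes are distinct, and
\begin{equation}\label{eq:cross}
\{\alpha,\alpha'\},\{\beta,\beta'\}\text{ have distance }D-1,\qquad\{\alpha,\beta'\},\{\alpha',\beta\}\text{ have distance }1.
\end{equation}
Of two partners, we call the lexicographically smaller one {\em leading}. We let $\cA$ be one of the following two sets, both of which are closed under taking partners:
\begin{enumerate}[~~(a)]\setlength{\itemsep}{0pt}
\item all pairs at distance at least 2, in which case $|\cA|=C(C-1-\kappa)/2$;
\item all such pairs with $\alpha_1\ne\beta_1$, in which case $|\cA|=(C/2)(C/2-1)$.
\end{enumerate}
The first choice is for complete graphs and the second is for complete bipartite graphs.

Each class $\alpha$ has two vectors of variables, $a_\alpha\in\{0,1\}^p$ and $c_\alpha\in\{0,1\}^b$. Let $\cE$ be the family of 4-element sets that correspond to the monomials
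\begin{equation}\label{eq:monomials}
a_{\alpha,r}\,c_{\alpha,v}\,a_{\beta,s}\,c_{\beta,v'},\qquad(\alpha,\beta)\in\cA,\quad r,s\in[p],\quad v,v'\in\{0,1\}^\mu.
\end{equation}
Thus $|\cE|=|\cA|p^2b^2$. As in Example \ref{ex:basic}, each $a_\alpha$ will range over the vertices $0,e_1,\ldots,e_p$ of a simplex.

An {\em index} is a tuple $(\alpha,\beta,r,s,I)$ with $(\alpha,\beta)\in\cA$, $r,s\in[p]$ and $I\subseteq[\mu]$. Its {\em level} is 0 if $|I|\le1$. Otherwise its level is $\mu D+|I|$, where $D$ is the distance between $\alpha$ and $\beta$. A {\em cell} is an index with $|I|\ge2$ and $(\alpha,\beta)$ leading. Levels are at most $\mu(\kappa+1)$, and we set
\[B=b^{19},\qquad\Gamma=B^{\mu(\kappa+1)+1}.\]

\begin{defn}\label{def:Z}
The set $Z$ consists of the following points $z=(a,c,\iota)$, with heights $h(z)$. All vectors $a_\alpha,c_\alpha$ that are not mentioned are zero.
\begin{enumerate}\setlength{\itemsep}{2pt}\setcounter{enumi}{-1}
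\item The point with $a=0$ and $c=0$. Its height is 0.
\item For each index $(\alpha,\beta,r,s,I)$ of level 0 and each $v\in\{0,1\}^\mu$, the point with $a_\alpha=e_r$, $a_\beta=e_s$, $c_\alpha=\varphi_{I,1}$ and $c_\beta=e_v$. Its height is 0.
\item For each cell $(\alpha,\beta,r,s,I)$ and each $\theta=(\tau,\tau',y,y')\in\Theta_{T_I}$, the point with
\[a_\alpha=a_{\alpha'}=e_r,\quad a_\beta=a_{\beta'}=e_s,\quad c_\alpha=\varphi_{I,\tau},\quad c_{\alpha'}=\varphi_{I,\tau'},\quad c_\beta=y,\quad c_{\beta'}=y'.\]
Its height is $\lfloor B^\ell\eta(\theta)\rfloor$, where $\ell$ is the level of the cell.
\end{enumerate}
Here $\iota$ is a binary string of fixed length $O(\log(Cpb))$. It records the type (0, 1 or 2) and, where applicable, the index, $v$, $\tau$, $\tau'$ and $|y|$. We denote the set of coordinates of $z$ by $J'$.
\end{defn}

The string $\iota$ does not occur in the monomials \eqref{eq:monomials}. It only makes $Z$ easy to recognize. Since $|\eta|\le b^9$, we have $|h|\le\Gamma$.

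\subsection{Counting vertices}

\begin{thm}\label{thm:vertices}
Let $h':Z\to\R$ satisfy $|h'-h|\le1$. Then $P_\cE(Z,h')$ has at least $(b^{3/2}/64)^{|\cE|}$ vertices $q$ with $\|q\|_\infty\le\Gamma$.
\end{thm}
\begin{proof}
Arrange the coefficients $q_S$ in $b\times b$ matrices, so that
\[q(z)=q_\emptyset+\sum_{(\alpha,\beta)\in\cA}~\sum_{r,s\in[p]}a_{\alpha,r}a_{\beta,s}~c_\alpha^TQ^{\alpha\beta}_{rs}c_\beta.\]
For each index, let $w^{\alpha\beta}_{rs}(I)=2^{-|I|}(Q^{\alpha\beta}_{rs})^T\chi_I$, and give this vector the level of the index. These vectors and $q_\emptyset$ form a linear coordinate system for $q$. Omitting $\alpha,\beta,r,s$, we have for binary $c,c'$
\begin{equation}\label{eq:expand}
c^TQc'=\sum_{I\subseteq[\mu]}2^{|I|}\hat c(I)\,w(I)^Tc'.
\end{equation}
This sum has $b$ terms, and the term for $I$ is at most $b^2\|w(I)\|_\infty$ in absolute value.

For each cell, fix a pattern for $\Theta_{T_I}$. Call a point of $Z$ {\em selected} if it has type 0 or 1, or if its tuple $\theta$ is selected by the pattern of its cell. We claim that the equations $h'(z)+q(z)=0$ for the selected points have a unique solution, that this solution has $h'(z)+q(z)>0$ at all other points of $Z$, and that its vectors of level $\ell$ satisfy
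\begin{equation}\label{eq:growth}
\|w\|_\infty\le b^7B^\ell.
\end{equation}
We solve the equations in order of increasing level.

The point of type 0 determines $q_\emptyset$, and $|q_\emptyset|\le1$. By \eqref{eq:triangular} and \eqref{eq:expand}, at a point of type 1 we have $q(z)=q_\emptyset+w(\emptyset)_v$ if $I=\emptyset$, and $q(z)=q_\emptyset+w(I)_v+\frac12w(\emptyset)_v$ if $|I|=1$. These points therefore determine the vectors of level 0, and all their entries are at most 3 in absolute value.

Now take a cell $(\alpha,\beta,r,s,I)$ of level $\ell$, and assume that all vectors of lower level have been determined and satisfy \eqref{eq:growth}. Let $w=w^{\alpha\beta}_{rs}(I)$ and $w'=w^{\alpha'\beta'}_{rs}(I)$. At a point of this cell, \eqref{eq:cross} shows that at most four matrices contribute to $q(z)$. They are $Q^{\alpha\beta}_{rs}$, $Q^{\alpha'\beta'}_{rs}$, and at most one matrix for each of $\{\alpha,\alpha'\}$ and $\{\beta,\beta'\}$. All vectors of the last two matrices have level at most $\mu(D-1)+\mu<\ell$. For the first two, \eqref{eq:triangular} shows that only $I$ and its proper subsets contribute to \eqref{eq:expand}. Hence
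\[q(z)=\tau w^Ty+\tau'w'^Ty'+\zeta(z),\qquad|\zeta(z)|\le1+4b^{10}B^{\ell-1},\]
where $\zeta(z)$ depends on $q$ only through $q_\emptyset$ and vectors of lower level. Define $\eta'(\theta)=B^{-\ell}(h'(z)+\zeta(z))$. Then
\[|\eta'(\theta)-\eta(\theta)|~\le~B^{-\ell}\big(3+4b^{10}B^{\ell-1}\big)~\le~5b^{10}/B~\le~b^{-7}.\]
We apply Lemma \ref{lem:pair} to the unknowns $B^{-\ell}(w,w')$. It shows that the selected points of the cell determine $(w,w')$, that the other points of the cell have positive slack, and that \eqref{eq:growth} holds. Each vector of positive level occurs as $w$ or $w'$ for exactly one cell, so the claim follows.

The solution $q$ is therefore a vertex of $P_\cE(Z,h')$. Since $Q=b^{-1}\sum_I2^{|I|}\chi_Iw(I)^T$, we have $\|q\|_\infty\le b^8B^{\mu(\kappa+1)}\le\Gamma$. Different choices of patterns give different sets of tight inequalities, and hence different vertices.

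It remains to count the choices. By \eqref{eq:patterns}, a cell has at least $2^{2b(\mu+|I|-4)}$ patterns. For each $I$ with $|I|\ge2$ there are $|\cA|p^2/2$ cells. Using $\mu(\mu+1)\le2b$, the logarithm of the number of choices is at least
\[|\cA|p^2b\sum_{|I|\ge2}(\mu+|I|-4)~\ge~|\cA|p^2b\Big(b\big(\tfrac32\mu-4\big)-\mu(\mu+1)\Big)~\ge~|\cE|\big(\tfrac32\mu-6\big).\qedhere\]
\end{proof}

\section{Lifting to facet-defining inequalities}

A vertex of $P_\cE(Z,h)$ need not give a facet, even when $h$ is quadratic. The tight points determine $q$ once $h$ is given, but they do not determine $h$. In this section, we add variables whose tight points determine $h$ as well, up to a scalar.

\subsection{Heights of the form $L(L-1)$}

Let $\cE$ be a family of 4-element subsets of a finite set $J_0$. Let $L$ be an affine function with integer coefficients such that $|L|\le2^m$ on $\{0,1\}^{J_0}$. We enlarge $J_0$ to a set $J$ by adding $26(m+1)+2$ variables
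\[\sigma,\sigma'\in\{0,1\}^{13(m+1)},\qquad\delta,\delta'\in\{0,1\},\]
and we continue to write $z$ for the variables in $J_0$.

\begin{thm}\label{thm:lift}
Let $\cS$ be a family of nonempty subsets of $J$ that satisfies the following conditions:
\begin{enumerate}[~~S1.]\setlength{\itemsep}{0pt}
\item $\cS$ contains $\cE$ and all subsets of $J$ of size one or two;
\item every member of $\cS$ has size at most four;
\item every member of $\cS$ with at least two elements outside $J_0$ has size two.
\end{enumerate}
Then $f(\MP(\cS))$ is at least the number of vertices $q$ of $P_\cE\big(\{0,1\}^{J_0},L(L-1)\big)$ that have $q_S\ge0$ for all $S\in\cE$.
\end{thm}
\begin{proof}
Let $\Omega$ be the set of binary points that satisfy
\[\delta\sigma_i=0,\qquad\delta'\sigma'_j=0,\qquad\sigma_i\sigma'_j=0\qquad\text{for all }i,j.\]
This set is down-closed, and by S1 it gives a face $P'$ of $\MP(\cS)$. For a vertex $q$ as in the statement, define
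\[u=L(z)+\lambda^T\sigma+\lambda^T\sigma'-3\cdot2^m(2-\delta-\delta'),\qquad F_q=u(u-1)+q_\emptyset\,\delta\delta'+\sum_{S\in\cE}q_Sz^S.\]
After replacing the square of each variable by the variable itself, $F_q$ is an $\cS$-polynomial. It is nonnegative on $\Omega$. If $\delta\delta'=0$, this holds because $u$ is an integer and $q_S\ge0$ for $S\in\cE$. If $\delta=\delta'=1$, then $\sigma=\sigma'=0$ and
\begin{equation}\label{eq:mainmode}
F_q=L(z)(L(z)-1)+q(z)\ge0.
\end{equation}
At the origin we have $u\le-5\cdot2^m$, so $F_q$ takes there a positive value that does not depend on $q$.

We now verify the condition in F2. Let $F$ be an $\cS$-polynomial that vanishes at the zeros of $F_q$ in $\Omega$. Let $W$ be the set of points of $\Omega$ with $\delta\delta'=0$ and $z^S=0$ for all $S\in\cE$. Then $W$ is down-closed and $F_q=u(u-1)$ on $W$. Moreover, $W=W_1\cup W_2$, where $W_1$ is the part with $\delta=0$ and $\sigma'=0$, and $W_2$ is the part with $\delta'=0$ and $\sigma=0$.

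Fix $z$ and $\delta'$ in $W_1$. Then $\sigma$ is unrestricted, and $u=\lambda^T\sigma-t$ with
\[t=3\cdot2^m(2-\delta')-L(z)\in[2\cdot2^m,\,7\cdot2^m].\]
By S3, the restriction of $F$ has degree at most two in $\sigma$, and its coefficient $2\gamma$ of $\sigma_1\sigma_2$ does not depend on $z$ or $\delta'$. Lemma \ref{lem:hyper} gives $F=\gamma F_q$ on $W_1$. In the same way, $F=\gamma'F_q$ on $W_2$ for some $\gamma'$. The origin belongs to both sets, so $\gamma=\gamma'$.

Thus $F-\gamma F_q$ vanishes on $W$. By F3, it only contains monomials whose incidence vectors are outside $W$. If such a vector is outside $\Omega$, then the monomial is zero on all of $\Omega$. Otherwise the monomial is divisible by $\delta\delta'$ or by some $z^S$ with $S\in\cE$. By S3 and S2, respectively, it is then equal to that divisor. Hence there is a vector $\tilde q$ such that
\[F-\gamma F_q=\tilde q_\emptyset\,\delta\delta'+\sum_{S\in\cE}\tilde q_Sz^S\qquad\text{on }\Omega.\]
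It follows that $\tilde q(z)=0$ for every $z$ at which \eqref{eq:mainmode} holds with equality. As $q$ is a vertex, this forces $\tilde q=0$. By F2, the inequality $F_q\ge0$ defines a facet of $P'$.

Suppose that $F_q$ and $F_{q'}$ define the same facet. Then they are proportional on $\Omega$, and they are equal there because they have the same positive value at the origin. By \eqref{eq:mainmode}, we get $q(z)=q'(z)$ for all binary $z$, and so $q=q'$. The theorem now follows from F1.
\end{proof}

\subsection{Encoding the heights}

We return to $J'$, $\cE$, $Z$ and $h$ from Section \ref{sec:construction}. In order to make the coefficients $q_S$ nonnegative, we shift the heights to
\[\tilde h(z)=h(z)-\Gamma\sum_{S\in\cE}z^S.\]
Let $\omega$ be the least integer with $2^\omega>\Gamma(1+|\cE|)$, so that $|\tilde h|<2^\omega$ on $Z$.

\begin{lem}\label{lem:circuit}
There is a circuit of NAND gates that decides whether an input $z\in\{0,1\}^{J'}$ belongs to $Z$ and, if it does, outputs the $\omega+1$ binary digits of $\tilde h(z)+2^\omega$. Its number of gates $N$ satisfies
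\[N+|J'|+\omega~\le~C(p+b)\big(\log(Cpb)\big)^{O(1)}.\]
\end{lem}

The circuit checks each entry of $a$ and $c$ against the short string $\iota$. The details are in the Appendix.

\begin{prop}\label{prop:encode}
There are a set $J_0\supseteq J'$, an integer $m\ge0$, and an affine function $L$ with integer coefficients and $|L|\le2^m$ on $\{0,1\}^{J_0}$, such that $P_\cE\big(\{0,1\}^{J_0},L(L-1)\big)$ has at least $(b^{3/2}/64)^{|\cE|}$ vertices with $q_S\ge0$ for all $S\in\cE$. Moreover, for an absolute constant $\gamma_0>0$,
\begin{equation}\label{eq:size}
|J_0|+26(m+1)+2~\le~C(p+b)\big(\log(Cpb)\big)^{\gamma_0}.
\end{equation}
\end{prop}
\begin{proof}
We obtain $J_0$ by adding two variables $g_i,g'_i$ to $J'$ for each gate $i\in[N]$ of the circuit in Lemma \ref{lem:circuit}. The variable $g_i$ represents the value of the gate. If $x$ and $x'$ are the variables that represent its inputs, let
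\[\Psi_i=x+x'+2g_i-g'_i-2.\]
For binary values, some $g'_i$ makes $\Psi_i$ zero if and only if $g_i=1-xx'$. Let $\Psi_0$ be the variable of the accepting gate minus 1, and let $\Psi=\sum_{i=0}^N4^i\Psi_i$. As $|\Psi_i|\le3$, we have $\Psi=0$ if and only if all $\Psi_i$ are zero. Therefore the binary zeros of $\Psi$ project exactly onto $Z$.

Let $H$ be the affine function that reads the output variables as a binary number and subtracts $2^\omega$. Then $|H|\le2^\omega$ at all binary points, and $H=\tilde h(z)$ when $\Psi=0$. Define
\[R=4^\omega,\qquad L=R+H+5R\Psi.\]
We have $|L|\le2^m$ for some $m=O(N+\omega)$, and \eqref{eq:size} follows from Lemma \ref{lem:circuit}.

Let $h'=h+\tilde h^2/(2R-1)$ on $Z$, so that $|h'-h|\le1$. Let $q$ be one of the vertices of $P_\cE(Z,h')$ given by Theorem \ref{thm:vertices}, and set
\[\bar q_\emptyset=(2R-1)q_\emptyset-R(R-1),\qquad\bar q_S=(2R-1)(q_S+\Gamma)\ge0\quad\text{for }S\in\cE.\]
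At a binary point with $\Psi=0$ we have $L(L-1)=R(R-1)+(2R-1)\tilde h+\tilde h^2$, and hence
\begin{equation}\label{eq:scaled}
L(L-1)+\bar q(z)=(2R-1)\big(h'(z)+q(z)\big).
\end{equation}
At a binary point with $\Psi\ne0$ we have $|L|\ge3R$, and so $L(L-1)\ge6R^2$. Since $\Gamma\le R$, we also have $\bar q(z)\ge\bar q_\emptyset\ge-3R^2$. Thus $\bar q$ is feasible. By \eqref{eq:scaled}, its tight inequalities have the same normal vectors as those of $q$, so it is a vertex. The map $q\mapsto\bar q$ is injective.
\end{proof}

\subsection{The number of facets for $K_n$ and $K_{n,n}$}

Each monomial in \eqref{eq:monomials} is a product of two terms of the form $a_{\alpha,r}c_{\alpha,v}$. There are $Cpb$ such terms, and for suitable parameters this is much larger than the number of variables in \eqref{eq:size}. We can therefore use almost all nodes of the graph to represent them. This gives the main result.

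\begin{thm}\label{thm:main}
Let $P$ be one of $\CUT(K_n)$, $\BQP(K_n)$, $\CUT(K_{n,n})$ and $\BQP(K_{n,n})$, and let $d$ be its dimension. Then, as $n\to\infty$,
\[\tfrac34d\log d-O(d\log\log d)~\le~\log f(P)~\le~\tfrac34d\log d+O(d).\]
In particular, $f(\CUT(K_n))=n^{(3/4+o(1))n^2}$ and $f(\BQP(K_{n,n}))=n^{(3/2+o(1))n^2}$.
\end{thm}
\begin{proof}
Each of these polytopes is a 0/1 polytope in $\R^d$ with $2^{O(\sqrt d)}$ vertices. The upper bound thus follows from Lemma \ref{lem:upper}.

For the lower bound, recall that $\CUT(K_n)$ is isomorphic to $\BQP(K_{n-1})$. Setting one edge variable of $\CUT(K_{n,n})$ to zero contracts that edge, and gives a face isomorphic to $\CUT(K_{1,n-1,n-1})$, and hence to $\BQP(K_{n-1,n-1})$. Replacing $n$ by $n-1$ changes $d\log d$ by only $O(n\log n)$. By F1, it is enough to treat $\BQP(G)$. Changing notation, let $G$ have $n$ nodes, with $G=K_n$ or $G=K_{n/2,n/2}$. We use choice (a) or (b) of $\cA$, respectively, and assume that $n$ is large.

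\medskip\noindent{\bf Step 1: Parameters.} Let
\[\kappa=\lceil\log\log n\rceil,\qquad\mu=\big\lfloor\log n-(\gamma_0+3)\log\log n\big\rfloor,\qquad p=\Big\lfloor\frac{n-n/\log n}{Cb}\Big\rfloor.\]
Then $Cb\le2n/(\log n)^{\gamma_0+2}$ and $1\le p\le b$, and
\[n-2n/\log n~\le~Cpb~\le~n-n/\log n.\]
Take $J_0$, $L$ and $m$ from Proposition \ref{prop:encode}, and let $J$ be the enlarged set in Theorem \ref{thm:lift}. By \eqref{eq:size}, we have $|J|\le4n/(\log n)^2$, and therefore $Cpb+2|J|\le n$.

\medskip\noindent{\bf Step 2: A face of $\BQP(G)$.} We label nodes of $G$ by monomials. If $G$ is complete, we use one node for each variable in $J$ and one node for each product $a_{\alpha,r}c_{\alpha,v}$. If $G$ is bipartite, we number its sides 0 and 1. We then use one node on each side for each variable in $J$, and one node on side $\alpha_1$ for each product $a_{\alpha,r}c_{\alpha,v}$. By Step 1, there are enough nodes in both cases.

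First pass to the face on which $x_i=0$ for every unlabeled node, and on which the valid inequality $x_i+x_j-2x_ix_j\ge0$ is tight whenever $i$ and $j$ carry the same variable. On this face the copies of a variable are equal. Hence the product of any variable in $J$ with any node variable is a coordinate.

Next, let $x$ be the variable of a node labeled $ac$, where $a=a_{\alpha,r}$ and $c=c_{\alpha,v}$. Rosenberg's inequality \cite{Rosenberg}
\[ac-2ax-2cx+3x\ge0\]
holds for binary values, with equality exactly when $x=ac$. Pass to the face on which all these inequalities are tight.

The vertices of the resulting face are parametrized by $\{0,1\}^J$, and each coordinate is zero, a label, or a product of two labels. After deleting zero and repeated coordinates, the face is $\MP(\cS)$ for some family $\cS$. Condition S1 holds because the two product nodes that form a monomial \eqref{eq:monomials} are adjacent. Condition S2 holds because labels have degree at most two. Condition S3 holds because variables outside $J_0$ occur only in labels of degree one.

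\medskip\noindent{\bf Step 3: Counting.} By F1, Theorem \ref{thm:lift} and Proposition \ref{prop:encode},
\[\log f(\BQP(G))~\ge~|\cE|\big(\tfrac32\mu-6\big).\]
We have $|\cE|=\frac12(Cpb)^2\big(1-\frac{\kappa+1}C\big)$ in case (a), and $|\cE|=\frac14(Cpb)^2\big(1-\frac2C\big)$ in case (b). In both cases
\[|\cE|=d\Big(1-O\Big(\frac{\log\log d}{\log d}\Big)\Big),\qquad\mu=\tfrac12\log d-O(\log\log d),\]
which gives the lower bound.
\end{proof}

\begin{rmk}
Node permutations and switchings generate a group of order $2^{O(n\log n)}$. Theorem \ref{thm:main} therefore remains true if facets are counted up to these symmetries. By Lemma \ref{lem:upper}, it also remains true if all faces are counted.
\end{rmk}

\section{Consequences for coefficients and related polytopes}

Theorem \ref{thm:main} implies that inequalities with small coefficients make up a vanishing share of the facets.

\begin{prop}
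Let $d=\binom n2$. There is a constant $\gamma_1$ such that, for large $n$, at most a $2^{-d}$ fraction of the facets of $\CUT(K_n)$ have an integer normal vector with entries of absolute value at most $n^{3/2}/(\log n)^{\gamma_1}$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:main}, there are at least $(n^{3/2}/(\log n)^{\gamma})^d$ facets for some constant $\gamma$. A facet is determined by its outer normal vector, and at most $(3M)^d$ integer vectors have entries bounded by $M\ge1$. Take $\gamma_1=\gamma+1$.
\end{proof}

The lower bound also passes to every polytope that has a large boolean quadric polytope as a face. We first consider cardinality constraints, as in \cite{CDG,Mehrotra}.

\begin{prop}
Let $0\le l\le u\le n$ be integers, let $t=\min\{u,\,n-l,\,\lfloor n/2\rfloor\}$, and let
\[P=\conv\big\{\big(x,(x_ix_j)_{i<j}\big):x\in\{0,1\}^n,~l\le|x|\le u\big\}.\]
Then $f(P)\ge t^{(3/4-o(1))t^2}$ as $t\to\infty$. If $t=\Omega(n)$, then $\log f(P)=\Theta(n^2\log n)$.
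\end{prop}
\begin{proof}
By the choice of $t$, there is an integer $k\in[l,u]\cap[t,n-t]$. Make the valid inequalities $(x_i+x_{t+i}-1)^2\ge0$ tight for $i\in[t]$. Of the last $n-2t$ variables, fix $k-t$ to one and the others to zero. Every choice of $x_1,\ldots,x_t$ then gives $|x|=k$, so this face is affinely isomorphic to $\BQP(K_t)$. Now apply F1, Theorem \ref{thm:main} and Lemma \ref{lem:upper}.
\end{proof}

The {\em linear ordering polytope} $\mathrm{LO}_n\subseteq\R^{\binom n2}$ is the convex hull of the binary vectors that record, for a linear order of $[n]$ and each $i<j$, whether $i$ precedes $j$.

\begin{prop}
We have $\log f(\mathrm{LO}_n)=\Theta(n^2\log n)$.
\end{prop}
\begin{proof}
Maksimenko \cite{Maksimenko} proved that $\BQP(K_t)$ is linearly isomorphic to a face of $\mathrm{LO}_{2t}$. Also, $\mathrm{LO}_{n-1}$ is the face of $\mathrm{LO}_n$ on which $n$ comes last. The lower bound follows from F1 and Theorem \ref{thm:main} with $t=\lfloor n/2\rfloor$. By Lemma \ref{lem:upper}, every 0/1 polytope in $\R^d$ has at most $(17d)^d$ facets, which gives the upper bound.
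\end{proof}

\section{Conclusions}

We have shown that the cut and boolean quadric polytopes of complete graphs and of balanced complete bipartite graphs have $d^{(3/4+o(1))d}$ facets. The exponent has two sources. Independent choices of nested tight sets on the fibers account for a factor $d^{(1/2+o(1))d}$. Perturbations that keep the order of the coefficients account for the remaining factor $d^{(1/4+o(1))d}$.

The two bounds in Theorem \ref{thm:main} differ in their error terms. We do not know whether $\log f(\CUT(K_n))=\frac34d\log d+O(d)$. The leading constant for the linear ordering polytope also remains open.

\section*{Appendix}
This appendix contains the proofs of Lemmas \ref{lem:hyper} and \ref{lem:circuit}.

\subsubsection*{Proof of Lemma \ref{lem:hyper}}
\begin{proof}
We identify a binary vector $\sigma$ with its support and call $\lambda^T\sigma$ its weight. Every integer in $[0,7\cdot2^m]$ is the weight of a set that avoids any six prescribed indices. Indeed, we need at most seven indices of weight $2^m$ and at most one of each smaller weight. Call $(i,U)$ an {\em exchange} if $U$ is a set of one or two indices, $i\notin U$, and $U$ has weight $\lambda_i$.

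\medskip\noindent{\bf Claim.} {\em Let $Y$ be a set of at most three indices, and let $t'\in[2^m,7\cdot2^m]$ be an integer. If an affine function $A$ of the variables outside $Y$ vanishes on all sets of weight $t'$ that avoid $Y$, then $A$ is a multiple of $\sum_{j\notin Y}\lambda_j\sigma_j-t'$.}

\medskip To see this, let $(i,U)$ be an exchange that avoids $Y$. Choose a set $X$ of weight $t'-\lambda_i$ that avoids $Y\cup U\cup\{i\}$. Then $A$ vanishes at $X\cup\{i\}$ and at $X\cup U$, so its coefficients satisfy $A_i=\sum_{j\in U}A_j$. Thus indices of equal weight have equal coefficients, and doubling the weight doubles the coefficient. The linear part of $A$ is therefore proportional to the weights, and any one set of weight $t'$ determines the constant term. This proves the claim.

Subtracting $\gamma(\lambda^T\sigma-t)(\lambda^T\sigma-t-1)$ in multilinear form, we may assume that the coefficient of $\sigma_1\sigma_2$ in $F$ is zero. We must show that $F=0$. Let $\partial_iF$ denote the partial derivative of $F$ with respect to $\sigma_i$. It is an affine function of the other variables.

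If $X$ has weight $t$ and $1\notin X$, then $F$ vanishes at both $X$ and $X\cup\{1\}$. By the claim, $\partial_1F$ is a multiple of $\sum_{j\ne1}\lambda_j\sigma_j-t$. Its coefficient of $\sigma_2$ is zero, so $\partial_1F=0$. Hence $F$ does not depend on $\sigma_1$.

Now let $(i,U)$ be an exchange such that $F$ does not depend on the variables in $U$, and let $Y=U\cup\{i\}$. If $X$ avoids $Y$ and has weight $t-\lambda_i$ or $t+1-\lambda_i$, then
\[F(X\cup\{i\})=0\qquad\text{and}\qquad F(X)=F(X\cup U)=0.\]
Thus $\partial_iF$, which only involves variables outside $Y$, satisfies the hypothesis of the claim for two different values of $t'$. It follows that $\partial_iF=0$.

Each index $i\ne1$ of weight one forms an exchange with $U=\{1\}$, and each index of larger weight forms an exchange with two indices of half its weight. By induction on the weight, $F$ depends on no variable. As $F$ has a zero, $F=0$.
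\end{proof}

\subsubsection*{Proof of Lemma \ref{lem:circuit}}
\begin{proof}
Let $\nu=\log(Cpb)\ge4$. The string $\iota$ has $O(\nu)$ bits, so $|J'|=C(p+b)+O(\nu)$. We have $\log\Gamma=O(\kappa\mu^2)$ and $|\cE|\le2^{2\nu}$, so $\omega=O(\nu^3)$.

We use the standard fact that a computation on $O(\nu)$ input bits that takes time $\nu^{O(1)}$ can be carried out by a NAND circuit of size $\nu^{O(1)}$. Given $\kappa,\mu,p$ and $\iota$, each of the following tasks takes time $\nu^{O(1)}$.
\begin{enumerate}[~~(i)]\setlength{\itemsep}{2pt}
\item Check that $\iota$ lists parameters allowed by Definition \ref{def:Z}. This requires comparisons, a Hamming distance and a greatest common divisor.
\item Given the position of one entry of $a$ or $c$, decide whether $\iota$ prescribes its value, and compute the value if it does. An entry of $\varphi_{I,\tau}$ requires one parity test and one comparison, because the lexicographic position of an even string is given by its first $|I|-1$ bits. The only entries not prescribed are those of $c_\beta$ and $c_{\beta'}$ for a point of type 2.
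\item Compute $\tilde h(z)+2^\omega$, assuming that $z\in Z$. The height $h(z)$ depends only on $\iota$. The sum $\sum_{S\in\cE}z^S$ equals the sum of $|c_\alpha||c_\beta|$ over the pairs in $\cA$ with $a_\alpha,a_\beta\ne0$. At most four classes are involved, and the numbers $|c_\alpha|$ are determined by $\iota$, since $|\varphi_{I,\tau}|=\tau2^{\mu-|I|}$. All integers in this computation have $O(\nu^3)$ bits.
\end{enumerate}

A point belongs to $Z$ if and only if it passes test (i), all its prescribed entries are correct, and, for type 2, both $|c_\beta|$ and $|c_{\beta'}|$ equal the value of $|y|$ recorded in $\iota$. We use one circuit for each of (i) and (iii), and one circuit for (ii) at each of the $C(p+b)$ entries. For each class, we count the ones in $c_\alpha$ with $O(b\mu)$ gates. A further $\nu^{O(1)}$ gates compare this count with the recorded value when the class is $\beta$ or $\beta'$. Taking the conjunction of all tests gives $C(p+b)\nu^{O(1)}$ gates in total.
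\end{proof}

\end{document}
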